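\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=black]{hyperref}

\title[A sharp projection theorem over division algebras]{A sharp discretised projection theorem in the complex, quaternionic and octonionic planes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\DD}{\mathsf{D}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{claim}[equation]{Claim}
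\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{ex}[equation]{Example}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\begin{abstract}
We find the sharp bound for exceptional sets of projections, and the least dimension of an $(s,t)$-Furstenberg set, in the planes over the complex numbers, the quaternions and the octonions. For example, if $K \subset \C^{2}$ is a Borel set of dimension $t$, and $E \subset \C$ has dimension $s > 1$, then the dimensions of the sets $\{mx + c : (m,c) \in K\}$, $x \in E$, have supremum at least $\min\{t,(s + t)/2,2\}$. In general, the answer is the smaller of the Szemer\'edi--Trotter exponent $(s + t)/2$ and an exponent coming from real subspaces, which is given by the Hopf--Stiefel numbers.

Over the reals, this is the theorem of Ren and Wang, which we do not use. We show that the scales at which a configuration of points and lines branches satisfy a sumset inclusion, and then apply an extension of Mann's theorem on the density of sumsets.
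\end{abstract}

\maketitle

\section{Introduction}

Write $\pi_{x}(m,c) := mx + c$, and let $\dim$ be Hausdorff dimension. For $x \in \R$, the maps $\pi_{x} \colon \R^{2} \to \R$ are rescaled orthogonal projections. Let $K \subset \R^{2}$ be a Borel set with $\dim K = t$, and let $0 < u \leq \min\{t,1\}$. Kaufman \cite{Ka} proved that the parameters $x$ with $\dim \pi_{x}(K) < u$ form a set of dimension at most $u$. Oberlin \cite{Ob} conjectured the stronger estimate
\begin{equation}\label{oberlin} \dim \{x \in \R : \dim \pi_{x}(K) < u\} \leq \max\{2u - t,0\}, \end{equation}
whose counterpart for finite sets follows from the Szemer\'edi--Trotter theorem. Bourgain \cite{Bo} improved on Kaufman's bound for $u$ close to $t/2$, and Orponen \cite{Or1} obtained a discretised improvement for product sets by adapting Solymosi's sum-product argument \cite{So}. Building on work of Orponen and Shmerkin \cite{OS1}, Ren and Wang \cite{RW} proved \eqref{oberlin}, together with the Furstenberg set conjecture in $\R^{2}$.

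The Szemer\'edi--Trotter theorem is also true in $\C^{2}$, by results of T\'oth \cite{To} and Zahl \cite{Za}. The estimate \eqref{oberlin} is not: the $2$-dimensional set $\R^{2} \subset \C^{2}$ has a $1$-dimensional image under $\pi_{x}$ for every real $x$. What is the correct bound over $\C$? Transversality \cite{PS} gives $\min\{u,2 + u - t\}$, and discretised sum-product theorems with small gains are known in $\C$ and in other algebras \cite{BG,He}. As far as we know, the sharp bound has remained open. It is the following.

\begin{thm}\label{complex} Let $K \subset \C^{2}$ be a Borel set with $\dim K = t$, and let $0 < u \leq \min\{t,2\}$. Then
\begin{displaymath} \dim \{x \in \C : \dim \pi_{x}(K) < u\} \leq \begin{cases} \max\{2u - t,0\}, & u \leq \max\{1,t - 1\}, \\ \max\{2u - t,1\}, & u > \max\{1,t - 1\}. \end{cases} \end{displaymath}
The bound is best possible for all such $t$ and $u$.
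\end{thm}

This is a case of a more general result. Let $\F$ be one of the algebras $\R,\C,\mathbb{H},\mathbb{O}$, identified with $\R^{n}$ for $n = 1,2,4,8$. For integers $a,b \geq 1$, the \emph{Hopf--Stiefel number} $a \circ b$ is the least $d$ such that
\begin{displaymath} (X + Y)^{d} = 0 \quad \text{in} \quad (\Z/2\Z)[X,Y]/(X^{a},Y^{b}). \end{displaymath}
Thus $a \circ 1 = a$ and $a \circ 2 = 2\lceil a/2 \rceil$. We set $a \circ b := 0$ if $a = 0$ or $b = 0$. For $s,t > 0$, define
\begin{equation}\label{sigma} \sigma(s,t) := \min\Big\{ \frac{s + t}{2}, \; \min_{a = 0,1,2,\ldots} \max\{t - a, \, a \circ \lceil s \rceil\} \Big\}. \end{equation}

\begin{definition} A set $F \subset \F^{2}$ is an \emph{$(s,t)$-Furstenberg set} if there is a set $K \subset \F^{2}$ with $\dim K \geq t$ such that, for every $(m,c) \in K$, the line $\{(x,mx + c) : x \in \F\}$ meets $F$ in a set of dimension at least $s$.
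\end{definition}

\begin{thm}\label{hausdorff} Let $0 < s \leq n$ and $0 < t \leq 2n$.
\begin{itemize}
\item[(a)] If $K \subset \F^{2}$ is a Borel set with $\dim K \geq t$, and $E \subset \F$ is any set with $\dim E \geq s$, then $\sup_{x \in E} \dim \pi_{x}(K) \geq \sigma(s,t)$.
\item[(b)] Every $(s,t)$-Furstenberg set $F \subset \F^{2}$ has $\dim F \geq s + \sigma(s,t)$.
\end{itemize}
Both bounds are attained, for all $\F$, $s$ and $t$.
\end{thm}

For $\F = \C$, the definition \eqref{sigma} reads
\begin{equation}\label{sigmaC} \sigma(s,t) = \begin{cases} \min\{t, \frac{s + t}{2}, \max\{1,t - 1\}, 2\}, & 0 < s \leq 1, \\[2pt] \min\{t,\frac{s + t}{2},2\}, & 1 < s \leq 2. \end{cases} \end{equation}
So the obstruction caused by the subfield $\R$ disappears as soon as $s > 1$. At $t = 2$, for instance, the exponent jumps from $1$ to $3/2$ as $s$ passes $1$. Over $\mathbb{H}$, there are also jumps at dimensions which no subalgebra has: $\sigma(3,4) = 3$, whereas $\sigma(s,4) > 7/2$ for $s > 3$.

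Theorem \ref{hausdorff} is deduced from an estimate at a single scale $\delta > 0$. We write $|F|_{\delta}$ for the $\delta$-covering number of $F$, and we use the discretisation of Katz and Tao \cite{KT}.\footnote{The notations $A \lesssim B$ and $A = O(B)$ both mean $|A| \leq CB$. The constant $C$ never depends on $\delta$.}

\begin{definition} A \emph{$(\delta,s)$-set} is a finite $\delta$-separated set $A \subset \R^{d}$ with $|A \cap B(x,r)| \lesssim (r/\delta)^{s}$ for all $x \in \R^{d}$ and $r \geq \delta$.
\end{definition}

Such sets are supplied by \cite[Proposition A.1]{FO}, whose short proof we recall in Section \ref{backToH}:

\begin{proposition}\label{FO} If $\delta \in 2^{-\N}$, every bounded set $A \subset \R^{d}$ contains a $(\delta,s)$-set of cardinality $\gtrsim \calH^{s}_{\infty}(A)\delta^{-s}$.
\end{proposition}

The only property of $\F$ that we need is the absence of zero divisors. A \emph{nonsingular product} is a bilinear map $\R^{p} \times \R^{q} \to \R^{n}$, written $(m,x) \mapsto mx$, such that $mx = 0$ implies $m = 0$ or $x = 0$. We call $\ell = (m,c) \in \R^{p} \times \R^{n}$ a \emph{line}, and keep the notation $\pi_{x}(\ell) = mx + c$. Here is the main theorem.

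\begin{thm}\label{main} Fix a nonsingular product, and let $s,t,\theta > 0$. There is $\eta > 0$ such that the following holds for all small enough $\delta > 0$. Let $\calL \subset B(0,2)$ be a finite set of lines, and for $\ell \in \calL$, let $X_{\ell} \subset B(0,2) \subset \R^{q}$ be non-empty and $\delta$-separated. Assume that
\begin{equation}\label{hyp} |\calL \cap B_{r}| \leq \delta^{-\eta}\left(\frac{r}{\delta}\right)^{t} \quad \text{and} \quad |X_{\ell} \cap B_{r}| \leq \delta^{-\eta}r^{s}|X_{\ell}| \end{equation}
for all $\ell \in \calL$ and all balls $B_{r}$ of radius $r \geq \delta$. Then
\begin{equation}\label{conclusion} |\{(x,\pi_{x}(\ell)) : \ell \in \calL, \, x \in X_{\ell}\}|_{\delta} \geq \delta^{t - \sigma(s,t) + \theta} \sum_{\ell \in \calL} |X_{\ell}|. \end{equation}
\end{thm}

Elekes' construction \cite{El} turns this into a sum-product estimate.

\begin{cor}\label{sumProduct} Let $\theta > 0$ and $0 < s \leq n$. If $A \subset \{a \in \F : 1/2 \leq |a| \leq 1\}$ is a $(\delta,s)$-set with $|A| \gtrsim \delta^{-s}$, then
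\begin{displaymath} |A + A|_{\delta}\,|A \cdot A|_{\delta} \gtrsim \delta^{-s - \sigma(s,2s) + \theta}. \end{displaymath}
\end{cor}

For $\F = \C$ and $s > 1$, the exponent $s + \sigma(s,2s)$ equals $\min\{5s/2,s + 2\}$. A piece of a lattice shows that this is sharp for $s \geq 4/3$.

\begin{remark} For $\F = \R$, these results are due to Ren and Wang \cite{RW}. Shen \cite{Sh} has treated the $p$-adic problem. Sharp bounds for projections of $\R^{d}$ onto real lines and hyperplanes are derived from \cite{RW} in \cite{C+}, and stronger real estimates under additional hypotheses appear in \cite{OS2,CSWZ}. Our proof uses none of these results, nor any discretised sum-product theorem. It does use a removal lemma, so the dependence of $\eta$ on $\theta$ is very poor.
\end{remark}

Here is an outline of the proof of Theorem \ref{main}. Expand all coordinates in a large base $M$. Suppose that the slopes of the lines through a typical point spread out in $a(i)$ real dimensions at the $i$th digit, and that the points on a typical line spread out in $b(j)$ dimensions at the $j$th digit. Turn a line about a point, slide along the new line, turn back, and slide back. This translates the original point by a vector $(0,(m' - m)(x' - x))$ of length about $M^{-i - j}$. For most pairs $(i,j)$, we show that these translations nearly preserve the local distribution of the configuration. They span at least $a(i) \circ b(j)$ dimensions, so the digits of $mx + c$ at and just before position $i + j$ have at least this much entropy. It remains to add up the entropies. This is a question about the density of a sumset of digit positions, and the Szemer\'edi--Trotter exponent comes out of Mann's theorem.

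Several of these ideas have precedents. Bourgain \cite{Bo} already exploits the fact that multiplication shifts the scales at which a set branches. The passage from approximate translation invariance to uniformity along a subspace is central to Hochman's inverse theorems \cite{Ho}. Local product structure is used to study projections by Orponen \cite{Or2} and Wu \cite{Wu}. Our stable pairs of scales are close to the direction stability of Cohen, Pohoata and Zakharov \cite{CPZ}.

Section \ref{discrete} describes the discrete problem about digit positions, and Section \ref{mainProof} proves Theorem \ref{main} and its consequences. The appendix contains the sharpness examples and the proof of the discrete theorem.

\section{The discrete situation}\label{discrete}

Let $\N = \{0,1,2,\ldots\}$ and $[a] := \{0,\ldots,a - 1\}$. Let $\oplus$ denote binary addition without carries, which makes $\N$ an abelian group. The coefficient $\binom{k + l}{k}$ is odd exactly when $k$ and $l$ have no binary digit $1$ in common. Deleting the common digits of $k$ and $l$ does not increase either number, and does not change $k \oplus l$. Hence $(X + Y)^{d} \neq 0$ modulo $(2,X^{a},Y^{b})$ if and only if $d \in [a] \oplus [b]$. In other words,
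\begin{equation}\label{xor} [a] \oplus [b] = [a \circ b]. \end{equation}
This description goes back to Yuzvinsky \cite{Yu}. It shows in particular that $a \circ b$ is symmetric, and non-decreasing in each variable. The numbers $a \circ b$ enter our problem through a classical theorem.

\begin{thm}[Hopf \cite{Hop}, Stiefel \cite{St}]\label{hopf} If $a,b \geq 1$ and there is a nonsingular product $\R^{a} \times \R^{b} \to \R^{d}$, then $d \geq a \circ b$.
\end{thm}

For $\F = \C$ we only need the cases $a,b \leq 2$, where $a \circ b = \max\{a,b\}$ and the theorem is trivial. The discrete result behind Theorem \ref{main} is the following.

\begin{thm}\label{mann} Let $\sigma > 0$, and let $a,b,d \colon \{0,\ldots,R\} \to \N$ satisfy $d(i + j) \geq a(i) \circ b(j)$ whenever $i + j \leq R$. Assume that
\begin{displaymath} a(0) \circ b(0) \geq \sigma \quad \text{and} \quad \sum_{i = 1}^{r} (a(i) + b(i)) \geq \sigma r, \qquad 1 \leq r \leq R. \end{displaymath}
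Then $d(0) + \ldots + d(R) \geq \sigma(R + 1)$.
\end{thm}

\begin{remark} For indicator functions, this is a form of Mann's theorem \cite{Ma}. The proof in the appendix follows Dyson's proof \cite{Dy} of that theorem, after a preliminary step based on \eqref{xor}. The two hypotheses correspond to the two terms in \eqref{sigma}.
\end{remark}

In the application, $d(i + j) \geq a(i) \circ b(j)$ will only be known for most pairs $(i,j)$. We dispose of the others with Green's removal lemma \cite[Theorem 1.5]{Gr}, applied in $\Z/3N\Z$:

\begin{thm}[Green]\label{removal} For every $\epsilon > 0$ there is $\rho > 0$ with the following property. If $A,B,D \subset \{0,\ldots,N\}$, and $i + j = k$ has at most $\rho N^{2}$ solutions in $A \times B \times D$, then all the solutions can be destroyed by deleting at most $\epsilon N$ elements from each of the three sets.
\end{thm}

\section{Proof of the main theorem}\label{mainProof}

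Write $\sigma := \sigma(s,t)$, so that $0 < \sigma \leq t$. Note that $p,q \leq n$. We choose, in this order, a small $\epsilon > 0$ and large integers $L$, $M$ and $N$. Implicit constants may depend on the product and on $s,t,\theta$, but not on these four parameters. It suffices to prove the theorem for $\eta = \epsilon$ and $\delta = M^{-N}$. Indeed, a general $\delta$ can be decreased to this form by a factor at most $M$, and the resulting constants are absorbed by halving $\eta$ and doubling $\theta$. We assume that \eqref{conclusion} fails, and seek a contradiction.

For a vector $v$ and $k \in \Z$, let $v_{k} := M^{-k}\lfloor M^{k}v \rfloor$, with the integer part taken in each coordinate. Thus $v_{k}$ determines $v_{k'}$ for $k' \leq k$. Logarithms, entropy $H$ and mutual information $I$ are taken in base $M$, and we write $\kappa := 1/\ln M$. Besides the chain rule and monotonicity of entropy, we use two standard facts.
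\begin{itemize}
\item Replacing a condition $Z$ by $(Y,Z)$ changes a conditional entropy, or a conditional mutual information, by at most $H(Y \mid Z)$. If $Z$ determines $Y$ up to $O(1)$ choices, then $H(Y \mid Z) = O(\kappa)$.
\item (Pinsker's inequality.) The expected total variation distance between the law of $Y$ given $(Y',Z)$ and the law of $Y$ given $Z$ is at most $(I(Y;Y' \mid Z)\ln M)^{1/2}$.
\end{itemize}

\subsection{Finding the branching scales} Let
\begin{displaymath} \Omega := \{(\ell,x) : \ell \in \calL, \, x \in X_{\ell}\}. \end{displaymath}
We regard $\ell = (m,c)$, $x$, $y := mx + c$ and the point $z := (x,y)$ as functions on $\Omega$.

\begin{claim}\label{branching} There are a probability measure $\PP$ on $\Omega$ and integers $0 \leq a(i) \leq p$ and $0 \leq b(j) \leq q$, for $0 \leq i,j < N$, with the following properties.
\begin{itemize}
\item[(i)] $H(m_{N} \mid m_{0},z_{N}) \geq (t - \sigma + \theta)N - O(\epsilon N)$.
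\item[(ii)] For all $0 \leq \lambda \leq r \leq N$,
\begin{displaymath} \sum_{\lambda \leq i < r} a(i) \geq H(m_{r} \mid m_{\lambda},z_{N}) - O(\epsilon N), \qquad \sum_{0 \leq j < r} b(j) \geq sr - O(\epsilon N). \end{displaymath}
\item[(iii)] If $a(i) \geq 1$, and $S$ is a set of at most $M^{a(i) - 1 + \epsilon}$ vectors depending only on $(m_{i},z_{N})$, then $\PP(m_{i + 1} \in S) \leq 2\epsilon$. If $b(j) \geq 1$, and $S$ is a set of at most $M^{b(j) - 1 + \epsilon}$ vectors depending only on $(x_{j},\ell)$, then $\PP(x_{j + 1} \in S) \leq 2\epsilon$.
\end{itemize}
\end{claim}

\begin{proof}[Proof of claim] Let $\PP'$ be the uniform measure on $\Omega$. At each element of $\Omega$, round the $2N$ numbers
\begin{displaymath} -\log \PP'(m_{i + 1} \mid m_{i},z_{N}) \quad \text{and} \quad -\log \PP'(x_{j + 1} \mid x_{j},\ell) \end{displaymath}
up to multiples of $\epsilon^{3}$, and call the results $\alpha(i)$ and $\beta(j)$. They are non-negative, and their sum is $O(N)$, because $\log |\Omega| = O(N)$. So there are at most $2^{O(N/\epsilon^{3})} \leq M^{\epsilon^{3}N}$ possible pairs of sequences $(\alpha,\beta)$. Fix the most frequent pair, and let $\PP$ be the uniform measure on the set where it occurs. From now on, expectations and entropies refer to $\PP$.

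For any functions $Y,Z$ on $\Omega$, we have $\PP(Y,Z) \leq M^{\epsilon^{3}N}\PP'(Y,Z)$, and also $\E \log \PP(Z) \geq \E \log \PP'(Z)$ by Jensen's inequality. Therefore
\begin{equation}\label{gibbs} H(Y \mid Z) \geq \E[-\log \PP'(Y \mid Z)] - \epsilon^{3}N. \end{equation}
The pair $(m_{N},z_{N})$ determines $\ell$ up to $O(\delta^{-\epsilon})$ choices by \eqref{hyp}, and then $x$ up to $O(1)$ choices. Hence $H(m_{N},z_{N}) \geq \log |\Omega| - O(\epsilon N)$. The failure of \eqref{conclusion} gives $H(m_{0},z_{N}) \leq \log |\Omega| - (t - \sigma + \theta)N + O(1)$, and (i) follows.

Given $(m_{i},z_{N})$, the variable $m_{i + 1}$ takes at most $M^{\alpha(i)}$ values on the support of $\PP$, since each of them has conditional $\PP'$-probability at least $M^{-\alpha(i)}$. The numbers
\begin{displaymath} \alpha(i) - H(m_{i + 1} \mid m_{i},z_{N}), \qquad 0 \leq i < N, \end{displaymath}
are therefore non-negative. By \eqref{gibbs} with $Y = m_{N}$ and $Z = (m_{0},z_{N})$, their sum is at most $2\epsilon^{3}N$. Call $i$ \emph{good} if the $i$th number is at most $\epsilon^{2}$. All but $2\epsilon N$ indices are good. Set $a(i) := \lceil \alpha(i) - 2\epsilon \rceil$ for good $i$, and $a(i) := 0$ otherwise. Since $H(m_{i + 1} \mid m_{i},z_{N}) \leq p$, we get $0 \leq a(i) \leq p$ and the first half of (ii).

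If $a(i) \geq 1$ and $S$ is as in (iii), then $|S| \leq M^{\alpha(i) - \epsilon}$. Conditioning on whether $m_{i + 1} \in S$, we find that
\begin{displaymath} \alpha(i) - \epsilon^{2} \leq H(m_{i + 1} \mid m_{i},z_{N}) \leq \log 2 + \alpha(i) - \epsilon\, \PP(m_{i + 1} \in S). \end{displaymath}
This gives the first half of (iii), because $\log 2 \leq \epsilon^{2}$ for large $M$. The numbers $b(j)$ are obtained from $\beta(j)$ in the same way. For the second half of (ii), note that $H(x_{r} \mid x_{0},\ell) \geq sr - O(\epsilon N)$ by \eqref{hyp} and \eqref{gibbs}.
\end{proof}

Next, we select the range of scales to work with. Put $\gamma := t - \sigma + \theta/2$, and choose $\lambda \in \{0,\ldots,N\}$ maximising $H(m_{N} \mid m_{\lambda},z_{N}) - \gamma(N - \lambda)$. Maximality gives $H(m_{r} \mid m_{\lambda},z_{N}) \geq \gamma(r - \lambda)$ for $r \geq \lambda$, so
\begin{equation}\label{aDense} \sum_{\lambda \leq i < r} a(i) \geq \gamma(r - \lambda) - O(\epsilon N), \qquad \lambda \leq r \leq N. \end{equation}
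By (i), the maximum is at least $\theta N/2 - O(\epsilon N)$. Since $(m_{\lambda},z_{N})$ determines $\ell_{\lambda}$ up to $O(1)$ choices, this implies
\begin{displaymath} H(\ell \mid \ell_{\lambda},z_{N}) \geq \gamma(N - \lambda) + \theta N/2 - O(\epsilon N). \end{displaymath}
On the other hand, $H(\ell \mid \ell_{\lambda}) \leq t(N - \lambda) + O(\epsilon N)$ by \eqref{hyp}. Subtracting, and using $t - \gamma \leq \sigma$, we get
\begin{equation}\label{upper} I(\ell;z_{N} \mid \ell_{\lambda}) \leq \sigma(N - \lambda) - \theta N/2 + O(\epsilon N). \end{equation}
We will contradict this, for small $\epsilon$, by proving
\begin{equation}\label{lower} I(\ell;z_{N} \mid \ell_{\lambda}) \geq \sigma(N - \lambda) - O(\epsilon N). \end{equation}

\subsection{Finding digits with large entropy} Let $w^{j} := mx_{j} + c$ be the height of the line $\ell$ above $x_{j}$, and abbreviate $w^{j}_{k} := (w^{j})_{k}$. The next claim is the geometric part of the proof.

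\begin{claim}\label{local} For all but $O(N^{3/2})$ of the pairs $0 \leq i,j < N$ with $i + j \leq N$,
\begin{equation}\label{localIneq} H(w^{j}_{k} \mid w^{j}_{k - 1},m_{i},x_{j}) \geq a(i) \circ b(j) - O(\epsilon), \qquad i + j - 2 \leq k \leq i + j. \end{equation}
\end{claim}

\begin{proof}[Proof of claim] \emph{Step 1: approximate independence.} Let $h := 20n + 50$. Let $\zeta$ be uniformly distributed on $[0,M^{h})^{n}$ and independent of $(\ell,x)$. It will serve as a random shift of our grids. Write $v^{i} := y - m_{i}x$, and for $i,j \geq 0$ define
\begin{align*} \Phi(i,j) & := H(m_{i + h} \mid m_{i},x_{j},(v^{i} + \zeta)_{i + j - h},\zeta), \\
\Psi(i,j) & := H(x_{j + h} \mid m_{i},x_{j},(w^{j} + \zeta)_{i + j - h},\zeta). \end{align*}
Both functions take values in $[0,nh]$. Since $v^{i}$ does not depend on $j$, the function $\Phi$ is non-increasing in $j$. Likewise, $\Psi$ is non-increasing in $i$. By telescoping, the sum of
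\begin{equation}\label{defect} [\Phi(i,j) - \Phi(i,j + 2h)] + [\Psi(i,j) - \Psi(i + 2h,j)] \end{equation}
over $0 \leq i,j < N$ is $O(N)$. Call $(i,j)$ \emph{stable} if \eqref{defect} is at most $N^{-1/2}$. All but $O(N^{3/2})$ pairs are stable. We prove \eqref{localIneq} for a stable pair with $i + j \leq N$. We may assume that $a := a(i)$ and $b := b(j)$ are both positive.

Write $Q := (m_{i},x_{j})$, and rescale by setting
\begin{align*} \mu & := M^{i}(m - m_{i}), & V & := M^{i + j}w^{j}, \\ \xi & := M^{j}(x - x_{j}), & W & := M^{i + j}(v^{i} + m_{i}x_{j}). \end{align*}
Then $\mu \in [0,1)^{p}$ and $\xi \in [0,1)^{q}$, and bilinearity gives
\begin{equation}\label{shear} W = V + \mu\xi. \end{equation}
Let $Z := (V + \zeta)_{-h}$ and $Z' := (W + \zeta)_{-h}$. Each bracket in \eqref{defect} is a conditional mutual information. For a fixed value of $Q$, the rescaling replaces the shift $\zeta$ by $M^{i + j}(\zeta - m_{i}x_{j})$ in the first, and by $M^{i + j}\zeta$ in the second. Only the shift modulo $M^{h}\Z^{n}$ matters, and in both cases it is still uniformly distributed. Stability therefore implies
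\begin{align*} I(\mu_{h} ; \xi_{h},(W + \zeta)_{h} \mid Q,\zeta,Z') & \leq N^{-1/2}, \\
I(\xi_{h} ; \mu_{h},(V + \zeta)_{h} \mid Q,\zeta,Z) & \leq N^{-1/2}. \end{align*}
By \eqref{shear}, $|W - V| = O(1)$. So $Z - Z'$ takes $O(1)$ values, and it is non-zero with probability $O(M^{-h})$, thanks to the random shift. Thus $H(Z - Z') \lesssim M^{-h/2}$. Replacing $Z'$ by $Z$ in the first inequality costs at most $2H(Z - Z')$. With $\Gamma := (Q,\zeta,Z)$, we obtain for large $N$ that
\begin{equation}\label{indep} I(\mu_{h} ; \xi_{h},(W + \zeta)_{h} \mid \Gamma) + I(\xi_{h} ; \mu_{h},(V + \zeta)_{h} \mid \Gamma) \lesssim M^{-h/2}. \end{equation}

\emph{Step 2: approximate translation invariance.} For probability measures $\nu,\nu'$ on $\R^{n}$, let
\begin{displaymath} \DD(\nu,\nu') := \inf \E \min\{1,|Y - Y'|\}, \end{displaymath}
where the infimum is over all couplings $(Y,Y')$ of $\nu$ and $\nu'$. This is a translation invariant metric, bounded by the total variation distance. We write $\nu + v$ for the translate of $\nu$ by $v$.

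Given $\Gamma$, let $\nu[e]$ be the conditional law of $V$ given $\mu_{h} = e$, and let $\nu'[f]$ be the conditional law of $W$ given $\xi_{h} = f$. Put $\tau := M^{-h/10} = M^{-2n - 5}$. By \eqref{indep} and Pinsker's inequality, the law of $V$ given $(\Gamma,\mu_{h},\xi_{h})$ is at expected $\DD$-distance $O(\tau^{2})$ from $\nu[\mu_{h}]$. The rounding of $V$ in \eqref{indep} contributes only $O(M^{-h})$ here. Similarly, the law of $W$ given $(\Gamma,\mu_{h},\xi_{h})$ is at expected distance $O(\tau^{2})$ from $\nu'[\xi_{h}]$. Since $W = V + \mu_{h}\xi_{h} + O(M^{-h})$, we conclude that
\begin{equation}\label{match} \E\, \DD(\nu[\mu_{h}] + \mu_{h}\xi_{h}, \, \nu'[\xi_{h}]) \lesssim \tau^{2}. \end{equation}

Given $\Gamma$, draw $e^{0},\ldots,e^{a}$ from the conditional law of $\mu_{h}$, and $f^{0},\ldots,f^{b}$ from the conditional law of $\xi_{h}$, all independently. We have $I(\mu_{h};\xi_{h} \mid \Gamma) \lesssim M^{-h/2}$ by \eqref{indep}, and $\DD \leq 1$. So Pinsker's inequality shows that \eqref{match} remains true with any pair $(e^{k},f^{l})$ in place of $(\mu_{h},\xi_{h})$. With probability $1 - O(\tau)$, therefore,
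\begin{displaymath} \DD(\nu[e^{k}] + e^{k}f^{l}, \, \nu'[f^{l}]) \leq \tau, \qquad 0 \leq k \leq a, \; 0 \leq l \leq b. \end{displaymath}
In this event, $\nu := \nu[e^{0}]$ is within $2\tau$ of $\nu[e^{k}] + (e^{k} - e^{0})f^{l}$ for all $k,l$. Comparing a general $l$ with $l = 0$ gives
\begin{equation}\label{invariance} \DD(\nu, \, \nu + (e^{k} - e^{0})(f^{l} - f^{0})) \leq 4\tau, \qquad 1 \leq k \leq a, \; 1 \leq l \leq b. \end{equation}

\emph{Step 3: the translations span many dimensions.} We claim that, with probability $1 - O(\epsilon)$, each $e^{k}$ with $k \geq 1$ is at distance at least $1/M$ from the affine span of $e^{0},\ldots,e^{k - 1}$, and that the same is true of the vectors $f^{l}$.

Fix $\zeta$. For each value of $\Gamma$, choose an affine $(a - 1)$-plane $\Pi(\Gamma)$ maximising the conditional probability of the event $\dist(\mu_{h},\Pi(\Gamma)) < 1/M$. The probability of failure at a given $k$ is at most the probability of this event. Since $i + j \leq N$, the pair $(m_{i},z_{N})$ determines $Q$, and determines $W$ and $V$ up to errors $O(1)$. So it determines $\Gamma$ up to $O(1)$ choices. The event in question therefore places $m_{i + 1} = m_{i} + M^{-i}\mu_{1}$ in a set of $O(M^{a - 1})$ vectors depending only on $(m_{i},z_{N})$. By Claim \ref{branching}(iii), it has probability at most $2\epsilon$. The argument for the vectors $f^{l}$ is the same, since $\Gamma$ is a function of $(x_{j},\ell)$ when $\zeta$ is fixed.

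Assume from now on that these separation conditions and \eqref{invariance} hold. Let $\bar{e}^{1},\ldots,\bar{e}^{a}$ and $\bar{f}^{1},\ldots,\bar{f}^{b}$ be orthonormal bases for the spans of the vectors $e^{k} - e^{0}$ and $f^{l} - f^{0}$, respectively. By Theorem \ref{hopf}, the linear map
\begin{displaymath} \R^{ab} \ni (r_{kl}) \mapsto \sum_{k,l} r_{kl}\,\bar{e}^{k}\bar{f}^{l} \end{displaymath}
has rank at least $d := a \circ b$. The set of pairs of orthonormal frames is compact, so the $d$th singular value of this map is $\gtrsim 1$. Hence there is a $d$-dimensional subspace $S \subset \R^{n}$ on which the map has a linear right inverse of norm $O(1)$.

The vectors $e^{k} - e^{0}$ have length $O(1)$ and span a parallelepiped of volume at least $M^{-n}$. By Cramer's rule, each $\bar{e}^{k}$ is a combination of them with coefficients $O(M^{n})$, and similarly for each $\bar{f}^{l}$. Consequently, every $v \in S \cap B(0,M^{3})$ is a combination of the products $(e^{k} - e^{0})(f^{l} - f^{0})$ with coefficients $O(M^{2n + 3})$, depending linearly on $v$. Round the coefficients to integers, and call the resulting vector $\hat{v}$. Then \eqref{invariance} and the triangle inequality give
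\begin{equation}\label{subspace} |v - \hat{v}| = O(1) \quad \text{and} \quad \DD(\nu,\nu + \hat{v}) = O(M^{2n + 3}\tau) < \epsilon. \end{equation}

\emph{Step 4: invariance gives entropy.} Keep $\nu$ and $S$ fixed, and let $v$ be uniformly distributed on $S \cap B(0,M^{3})$. For each value of $v$, choose a coupling witnessing \eqref{subspace}. This produces variables $Y,Y'$ with law $\nu$, such that $Y'$ is independent of $v$, and $Y'' := Y' + v$ satisfies $|Y - Y''| = O(1)$ on an event $G$ of probability at least $1 - \epsilon$.

Let $-3 \leq k \leq 0$. Given $Y'$, the variable $Y''_{k}$ takes $O(M^{d(k + 3)})$ values, each with probability $O(M^{-d(k + 3)})$. Thus $H(Y''_{k} \mid Y') = d(k + 3) + O(\kappa)$, and
\begin{displaymath} H(Y''_{k} \mid Y''_{k - 1}) \geq H(Y''_{k} \mid Y''_{k - 1},Y') \geq d - O(\kappa), \qquad -2 \leq k \leq 0. \end{displaymath}
On $G$, the variables $Y_{k}$ and $Y''_{k}$ determine each other up to $O(1)$ choices for every $k \leq 0$. For $-2 \leq k \leq 0$, it follows that
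\begin{align*} H(Y_{k} \mid Y_{k - 1}) & \geq \PP(G)\,H(Y''_{k} \mid Y''_{k - 1},G) - O(\kappa) \\
& \geq H(Y''_{k} \mid Y''_{k - 1}) - n\epsilon - O(\kappa) \geq d - O(\epsilon). \end{align*}

We have shown that $\nu[e^{0}]$ satisfies this entropy bound with probability $1 - O(\epsilon)$. Since $(\Gamma,e^{0})$ has the same law as $(\Gamma,\mu_{h})$, we get
\begin{displaymath} H(V_{k} \mid V_{k - 1},Q) \geq H(V_{k} \mid V_{k - 1},\Gamma,\mu_{h}) \geq d - O(\epsilon), \qquad -2 \leq k \leq 0. \end{displaymath}
This is \eqref{localIneq}, because $V_{k} = M^{i + j}w^{j}_{i + j + k}$.
\end{proof}

\subsection{Using the digits} For $\lambda < k \leq N$ and $0 \leq j < N$, define
\begin{displaymath} g(j,k) := \begin{cases} H(w^{j}_{k} \mid w^{j}_{k - 1},m_{k - j},x_{j}), & k - j \geq \lambda, \\ 0, & k - j < \lambda. \end{cases} \end{displaymath}
We want to add up these entropies over $k$, with a favourable $j$ for each $k$. The conditions for different $j$ are not nested, but this costs little if only a bounded number of values of $j$ is used.

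\begin{claim}\label{counting} For any $0 \leq j_{1} \leq \ldots \leq j_{L} < N$,
\begin{displaymath} \sum_{\lambda < k \leq N} \max_{1 \leq l \leq L} g(j_{l},k) \leq I(\ell;z_{N} \mid \ell_{\lambda}) + O(\kappa LN). \end{displaymath}
\end{claim}

\begin{proof}[Proof of claim] Put $j_{L + 1} := N$, and write
\begin{displaymath} G(j,k) := (\ell_{\lambda},x_{j},m_{k - j},w^{j}_{k - 1}), \qquad g'(j,k) := H(w^{j}_{k} \mid G(j,k)). \end{displaymath}
If $k - j \geq \lambda$ and $k > \lambda$, the last three entries of $G(j,k)$ determine $\ell_{\lambda}$ up to $O(1)$ choices. Hence $g(j,k) \leq g'(j,k) + O(\kappa)$ in all cases.

Let $j := j_{l}$ and $j' := j_{l + 1}$. Given $m_{k - j}$ and $x_{j'}$, the difference $w^{j'} - w^{j} = m(x_{j'} - x_{j})$ is known up to an error $O(M^{-k})$. Therefore
\begin{align*} H(w^{j}_{k} \mid G(j,k),x_{j'}) & \leq H(w^{j'}_{k} \mid \ell_{\lambda},x_{j'},m_{k - j},w^{j'}_{k - 1}) + O(\kappa) \\ & \leq g'(j',k) + O(\kappa). \end{align*}
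With $J(l,k) := I(w^{j}_{k};x_{j'} \mid G(j,k))$, this says that $g'(j,k) \leq g'(j',k) + J(l,k) + O(\kappa)$. Iterating,
\begin{equation}\label{iterate} \max_{1 \leq l \leq L} g(j_{l},k) \leq g'(N,k) + \sum_{l = 1}^{L} J(l,k) + O(\kappa L). \end{equation}

The variable $G(j,k + 1)$ determines both $G(j,k)$ and $w^{j}_{k}$, so
\begin{displaymath} J(l,k) \leq H(x_{j'} \mid G(j,k)) - H(x_{j'} \mid G(j,k + 1)). \end{displaymath}
Every $G(j,k)$ determines $(\ell_{\lambda},x_{j})$ and is determined by $(\ell,x_{j})$. Summing over $k$ thus gives at most $I(\ell;x_{j'} \mid \ell_{\lambda},x_{j})$. Summing also over $l$, the chain rule gives
\begin{displaymath} \sum_{l,k} J(l,k) \leq I(\ell;x_{N} \mid \ell_{\lambda}). \end{displaymath}
Finally, $w^{N}$ is a function of $(\ell,x_{N})$, and $|w^{N} - y| = O(\delta)$. Hence
\begin{align*} \sum_{k} g'(N,k) \leq H(w^{N}_{N} \mid \ell_{\lambda},x_{N}) & = I(\ell;w^{N}_{N} \mid \ell_{\lambda},x_{N}) \\ & \leq I(\ell;y_{N} \mid \ell_{\lambda},x_{N}) + O(\kappa). \end{align*}
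The last two bounds add up to $I(\ell;z_{N} \mid \ell_{\lambda}) + O(\kappa)$, so the claim follows from \eqref{iterate}.
\end{proof}

We can now prove \eqref{lower}, and we may assume that $\lambda + 3 \leq N$. Choose $L$ indices independently and uniformly from $\{0,\ldots,N - 1\}$, and let $g^{\ast}(k)$ be the maximum of $g(j,k)$ over the chosen indices $j$. By symmetry, a further independent index $j$ satisfies $g(j,k) > g^{\ast}(k)$ with probability at most $1/(L + 1)$. So we can fix a choice for which $g(j,k) \leq g^{\ast}(k)$ for all but $N^{2}/L$ pairs $(j,k)$.

Let $C$ be the implicit constant in \eqref{localIneq}, and set $d(k) := \lfloor g^{\ast}(k) + C\epsilon \rfloor \leq n$. Take $M$ so large that $\kappa L \leq \epsilon$. Then Claim \ref{counting} gives
\begin{equation}\label{dSum} \sum_{\lambda < k \leq N} d(k) \leq I(\ell;z_{N} \mid \ell_{\lambda}) + O(\epsilon N). \end{equation}
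Call $(i,j)$ \emph{admissible} if $\lambda + 3 \leq i < N$, $0 \leq j < N$ and $i + j \leq N$. For such a pair, $g(j,k)$ is at least the left hand side of \eqref{localIneq}, because $\lambda \leq k - j \leq i$. By Claim \ref{local}, all but $3N^{2}/L + O(N^{3/2})$ admissible pairs satisfy
\begin{equation}\label{inclusion} \min\{d(i + j - 2),d(i + j - 1),d(i + j)\} \geq a(i) \circ b(j). \end{equation}

For each $1 \leq a' \leq p$ and $1 \leq b' \leq q$, apply Theorem \ref{removal} to the sets $\{i \geq \lambda + 3 : a(i) = a'\}$, $\{j : b(j) = b'\}$ and
\begin{displaymath} \{\lambda + 3 \leq k \leq N : \min\{d(k - 2),d(k - 1),d(k)\} < a' \circ b'\}. \end{displaymath}
This is legitimate if $L$ and $N$ are large in terms of $\epsilon$. For the deleted indices $i$, $j$ and $k$, redefine $a(i) := 0$, $b(j) := 0$ and $d(k - 2) = d(k - 1) = d(k) := n$. Since $p \circ q \leq n$ by Theorem \ref{hopf}, the inequality \eqref{inclusion} now holds for every admissible pair. Only $O(\epsilon N)$ values have changed, so \eqref{aDense}, \eqref{dSum} and the bound for $b$ in Claim \ref{branching}(ii) remain valid.

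Let $\gamma' := t - \sigma + \theta/4 < \gamma$. Fix $s' \in [s - \theta/4,s)$ with $\lceil s' \rceil = \lceil s \rceil$, depending only on $s$ and $\theta$. Then
\begin{equation}\label{numerology} \gamma' + s' \geq \sigma \quad \text{and} \quad \lceil \gamma' \rceil \circ \lceil s' \rceil \geq \sigma. \end{equation}
The first inequality holds because $2\sigma \leq s + t$. The second follows by taking $a = \lceil \gamma' \rceil$ in \eqref{sigma}, since $t - a < \sigma$ for this $a$.

Choose $i^{\ast} \in \{\lambda + 3,\ldots,N\}$ and $j^{\ast} \in \{0,\ldots,N\}$ minimising
\begin{displaymath} \sum_{\lambda + 3 \leq i < i^{\ast}} (a(i) - \gamma') \quad \text{and} \quad \sum_{0 \leq j < j^{\ast}} (b(j) - s'). \end{displaymath}
Both minima are non-positive. So \eqref{aDense} and Claim \ref{branching}(ii) force $i^{\ast} \leq \lambda + O(\epsilon N)$ and $j^{\ast} = O(\epsilon N)$, and
\begin{displaymath} R := N - i^{\ast} - j^{\ast} \geq N - \lambda - O(\epsilon N). \end{displaymath}
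If $R < 1$, then \eqref{lower} is trivial. Otherwise, for $0 \leq r \leq R$, write $r^{-} := \max\{r - 1,0\}$ and
\begin{displaymath} \tilde{a}(r) := a(i^{\ast} + r^{-}), \quad \tilde{b}(r) := b(j^{\ast} + r^{-}), \quad \tilde{d}(r) := d(i^{\ast} + j^{\ast} + r - 2). \end{displaymath}
By \eqref{inclusion}, $\tilde{d}(r + r') \geq \tilde{a}(r) \circ \tilde{b}(r')$ whenever $r + r' \leq R$. By minimality,
\begin{displaymath} \tilde{a}(1) + \ldots + \tilde{a}(r) \geq \gamma' r \quad \text{and} \quad \tilde{b}(1) + \ldots + \tilde{b}(r) \geq s'r, \qquad 1 \leq r \leq R. \end{displaymath}
In particular, $\tilde{a}(0) = \tilde{a}(1) \geq \lceil \gamma' \rceil$ and $\tilde{b}(0) = \tilde{b}(1) \geq \lceil s' \rceil$. In view of \eqref{numerology}, Theorem \ref{mann} applies and gives
\begin{displaymath} \sum_{\lambda < k \leq N} d(k) \geq \sigma(R + 1) \geq \sigma(N - \lambda) - O(\epsilon N). \end{displaymath}
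With \eqref{dSum}, this proves \eqref{lower} and contradicts \eqref{upper}. Theorem \ref{main} follows. \qed

\subsection{Deducing the other results}\label{backToH}

\begin{proof}[Proof of Proposition \ref{FO}] Take a maximal subset $P \subset A$ with at most $(r/\delta)^{s}$ points in every dyadic cube of side $r \geq \delta$. By maximality, every point of $A$ lies in such a cube containing at least $(r/\delta)^{s}/2$ points of $P$. The maximal cubes of this kind are disjoint and cover $A$, so $\calH^{s}_{\infty}(A) \lesssim \delta^{s}|P|$. Now pass to a $\delta$-separated subset of $P$ of comparable cardinality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hausdorff}] Sharpness is shown in the appendix. Fix $0 < s' < s$, $0 < t' < t$ and a small $\theta > 0$, and write $\sigma' := \sigma(s',t')$. Since $\sigma' \to \sigma(s,t)$ as $s' \nearrow s$ and $t' \nearrow t$, it suffices to prove the lower bounds $\sigma' - 2\theta$ in (a) and $s' + \sigma' - 2\theta$ in (b). Bounded sets of lines and parameters can be moved into $B(0,1)$ by a scaling $(m,c,x,y) \mapsto (rm,r^{2}c,rx,r^{2}y)$. Below, $k_{0}$ is a large integer, and implicit constants do not depend on it.

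(a) We may assume that $E \subset B(0,1)$ and $\calH^{s'}_{\infty}(E) > 0$. By Frostman's lemma, we may also assume that $K \cap B(0,1)$ carries a probability measure $\mu$ with $\mu(B_{r}) \lesssim r^{t'}$. Suppose that $\dim \pi_{x}(K) < \sigma' - 2\theta$ for all $x \in E$. Cover each $\pi_{x}(K)$ by sets $U(x,k)$, $k \geq k_{0}$, where $U(x,k)$ is a union of at most $2^{k(\sigma' - 2\theta)}$ dyadic cubes of side $2^{-k}$. For each $x$, some $k$ satisfies
\begin{displaymath} \mu(\pi_{x}^{-1}(U(x,k))) \geq k^{-2}. \end{displaymath}
By subadditivity, one $k$ serves a set of parameters $x$ of $s'$-dimensional content $\gtrsim k^{-2}$. Put $\delta := 2^{-k}$, and pick a $(\delta,s')$-set $X$ of such parameters with $|X| \gtrsim k^{-2}\delta^{-s'}$.

Let $X_{\ell} := \{x \in X : \pi_{x}(\ell) \in U(x,k)\}$. The lines $\ell \in B(0,1)$ with $|X_{\ell}| \geq k^{-2}|X|/2$ have $\mu$-measure at least $k^{-2}/2$, and hence $t'$-dimensional content $\gtrsim k^{-2}$. Pick a $(\delta,t')$-set $\calL$ of them with $|\calL| \gtrsim k^{-2}\delta^{-t'}$. For large $k_{0}$, Theorem \ref{main} applies with the exponents $s',t'$, and gives
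\begin{displaymath} |X|\delta^{-\sigma' + 2\theta} \gtrsim k^{-4}|X|\delta^{-\sigma' + \theta}. \end{displaymath}
This is false for large $k_{0}$.

(b) For a set $U \subset \F^{2}$ and a line $\ell$, write $U^{\ell} := \{x \in B(0,1) : (x,\pi_{x}(\ell)) \in U\}$. By countable stability and scaling, we may assume that there is a set of lines $K \subset B(0,1)$ with $\calH^{t'}_{\infty}(K) > 0$ and $\inf_{\ell \in K} \calH^{s'}_{\infty}(F^{\ell}) > 0$. Suppose that $\dim F < s' + \sigma' - 2\theta$. Cover $F$ by sets $U(k)$, $k \geq k_{0}$, each a union of at most $2^{k(s' + \sigma' - 2\theta)}$ dyadic cubes of side $2^{-k}$. Using subadditivity twice, we find $k$ such that the lines $\ell \in K$ with $\calH^{s'}_{\infty}(U(k)^{\ell}) \gtrsim k^{-2}$ have $t'$-dimensional content $\gtrsim k^{-2}$. With $\delta := 2^{-k}$, Proposition \ref{FO} gives a $(\delta,t')$-set $\calL$ of such lines and $(\delta,s')$-sets $X_{\ell} \subset U(k)^{\ell}$, with $\sum_{\ell \in \calL} |X_{\ell}| \gtrsim k^{-4}\delta^{-s' - t'}$. By Theorem \ref{main}, $|U(k)|_{\delta} \gtrsim k^{-4}\delta^{-s' - \sigma' + \theta}$, which is again false for large $k_{0}$.
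\end{proof}

\begin{remark} This deduction works for every nonsingular product. Scalar multiplication $\C^{d - 1} \times \C \to \C^{d - 1}$, for example, gives the bound $s + \sigma(s,t)$ for Furstenberg sets of complex lines in $\C^{d}$.
\end{remark}

\begin{proof}[Proof of Theorem \ref{complex}] If the bound fails, then for some $u' < u$, the dimension $s$ of $E := \{x : \dim \pi_{x}(K) \leq u'\}$ exceeds it. By \eqref{sigmaC}, $\sigma(s,t) \geq u$, which contradicts Theorem \ref{hausdorff}(a). Conversely, $\sigma(s,t) < u$ if $0 < s < 2u - t$, and also if $s = 1$ and $u > \max\{1,t - 1\}$. In these cases, the examples for Theorem \ref{hausdorff}(a) have exceptional sets of dimension at least $s$. If necessary, we replace $K$ in those examples by a Borel subset of dimension exactly $t$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{sumProduct}] For $a,a' \in A$, let $\ell := (a,-aa')$ and $X_{\ell} := a' + A$. The norm of $\F$ is multiplicative, so the map $(a,a') \mapsto \ell$ is bi-Lipschitz, and \eqref{hyp} holds with $t = 2s$ for small $\delta$. We have $\pi_{a' + a''}(\ell) = aa''$, so the set in \eqref{conclusion} is contained in $(A + A) \times (A \cdot A)$. Since $\sum_{\ell} |X_{\ell}| = |A|^{3} \gtrsim \delta^{-3s}$, the corollary follows.
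\end{proof}

\appendix

\section{Examples, and the proof of the discrete theorem}

We begin with the sharpness of Theorem \ref{hausdorff}. There is one example for each term in \eqref{sigma}. The Cayley--Dickson construction provides $\F$ with an orthonormal basis $e_{0},\ldots,e_{n - 1}$ such that $e_{k}e_{l} = \pm e_{k \oplus l}$, and we use this basis to identify $\F$ with $\R^{n}$.

\begin{ex} Let $b := \lceil s \rceil$. Let $a$ attain the inner minimum in \eqref{sigma}, and write $u := \max\{t - a,a \circ b\}$. Comparison with $a = n$ shows that $a \leq a \circ b \leq u \leq n$. Let $S(k)$ be the span of $e_{0},\ldots,e_{k - 1}$. By \eqref{xor}, $S(a) \cdot S(b) \subset S(a \circ b)$. Choose a non-empty compact set $C \subset S(a \circ b)^{\perp}$ with Hausdorff and box dimensions $u - a \circ b$, and a compact set $E \subset S(b)$ with $\dim E = s$. Put
\begin{displaymath} U := S(a \circ b) + C \quad \text{and} \quad K := S(a) \times U. \end{displaymath}
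Then $\dim U = u$ and $\dim K = a + u \geq t$, while $\pi_{x}(K) = U$ for all $x \in E$. Moreover, $E \times U$ is an $(s,t)$-Furstenberg set of dimension $s + u$.
\end{ex}

The inner minimum in \eqref{sigma} is at most $\min\{t,n\}$. So it remains to treat the case $(s + t)/2 < \min\{t,n\}$, where the lattice construction of Kaufman and Mattila \cite{KM} carries over.

\begin{ex} Let $u := (s + t)/2$ and $\alpha := (t - s)/2$, so that $\alpha,s,u \in (0,n)$ and $u = \alpha + s$. Let $\delta_{k} \searrow 0$ rapidly, and define $P_{k} := \lceil \delta_{k}^{-\alpha/n} \rceil$ and $Q_{k} := \lceil \delta_{k}^{-s/n} \rceil$. Set
\begin{displaymath} J(P) := \{r \in [0,1] : \dist(r,P_{k}^{-1}\Z) \leq \delta_{k} \text{ for all } k\}, \end{displaymath}
and define $J(Q)$ and $J(PQ)$ similarly, using $Q_{k}$ and $P_{k}Q_{k}$. These compact sets have dimensions at least $\alpha/n$, $s/n$ and $u/n$, see \cite[Example 4.7]{Fa}. Hence $K := J(P)^{n} \times J(PQ)^{n}$ and $E := J(Q)^{n}$ satisfy $\dim K \geq t$ and $\dim E \geq s$.

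The lattice $\Z^{n} \subset \F$ is closed under multiplication. So, for every $k$, the bounded set $U := \bigcup_{x \in E} \pi_{x}(K)$ lies within $O(\delta_{k})$ of $(P_{k}Q_{k})^{-1}\Z^{n}$. This gives $|U|_{\delta_{k}} \lesssim \delta_{k}^{-u}$ and $|E \times U|_{\delta_{k}} \lesssim \delta_{k}^{-s - u}$. Therefore $\dim \pi_{x}(K) \leq u$ for all $x \in E$, and the $(s,t)$-Furstenberg set $E \times U$ has dimension at most $s + u$.
\end{ex}

\begin{proof}[Proof of Theorem \ref{mann}] We work in the abelian group $\Z \times (\N,\oplus)$, and call the first coordinate the \emph{level}. For a finite set $A$ in this group, let $A[r,r']$ be the number of its elements with level in $[r,r']$. Define
\begin{displaymath} A := \bigcup_{i = 0}^{R} \{i\} \times [a(i)] \quad \text{and} \quad B := \bigcup_{j = 0}^{R} \{j\} \times [b(j)]. \end{displaymath}
Both sets contain $0$. By \eqref{xor}, the part of $A + B$ at level $k \leq R$ is contained in $\{k\} \times [d(k)]$. It therefore suffices to prove that
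\begin{equation}\label{goal} (A + B)[0,R] \geq \sigma(R + 1). \end{equation}

We first enlarge $A$ at level $0$. For $e = (0,v) \in A$, consider the transform
\begin{displaymath} (A,B) \mapsto (A \cup (B + e), \, B \cap (A - e)). \end{displaymath}
It does not enlarge $A + B$, it keeps $0$ in $B$, and it preserves $A[r,r] + B[r,r]$ for every $r$. We claim that if the parts of $A$ and $B$ at level $0$ are $[a]$ and $[b]$, with $a,b \geq 1$, then finitely many transforms lead to $A[0,0] \geq a \circ b$.

We argue by induction on $b$, the case $b = 1$ being trivial. For $b > 1$, let $D$ be the power of two with $D < b \leq 2D$, and write $a = 2Dk + r$ with $1 \leq r \leq 2D$. By \eqref{xor},
\begin{displaymath} a \circ b = 2Dk + r \circ b = (2Dk + b) \circ r \leq 2D(k + 1). \end{displaymath}
If $r > D$, take $v = 2Dk + D$. The new set $A$ contains $[2D(k + 1)]$ at level $0$, and we are done. If $r \leq D$, take $v = 2Dk$. The new parts at level $0$ are $[2Dk + b]$ and $[r]$, and the induction hypothesis applies, since $r < b$.

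After these transforms, the hypotheses of the theorem give
\begin{equation}\label{star} A[0,r] + B[1,r] \geq \sigma(r + 1), \qquad 0 \leq r \leq R. \end{equation}
Discard the non-zero elements of $B$ at level $0$. We now show, by induction on $|B|$, that \eqref{star} implies \eqref{goal} for all finite sets $A,B$ with levels in $[0,R]$ such that the part of $B$ at level $0$ is $\{0\}$.

For $e \in A$, let $B(e)$ consist of those $f \in B$ for which $e + f$ has level at most $R$ and does not belong to $A$. Let $\lambda$ be the least level of an element $e \in A$ with $B(e) \neq \emptyset$, and let $\lambda := R + 1$ if there is none. Suppose that $B$ has an element at level $\beta$, where $1 \leq \beta \leq r \leq R$ and $r - \beta < \lambda$. Adding this element maps the part of $A$ with levels in $[0,r - \beta]$ into $A$, so
\begin{equation}\label{split} A[0,r] \geq A[0,\beta - 1] + A[0,r - \beta]. \end{equation}
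It follows that
\begin{equation}\label{initial} A[0,r] \geq \sigma(r + 1), \qquad 0 \leq r < \lambda. \end{equation}
Indeed, this is \eqref{star} if $B[1,r] = 0$, and otherwise it follows from \eqref{split} by induction on $r$. If $\lambda = R + 1$, then \eqref{initial} gives \eqref{goal}, because $A \subset A + B$. This covers the case $|B| = 1$.

Otherwise, take $e \in A$ at level $\lambda$ with $B(e) \neq \emptyset$, and set
\begin{displaymath} A' := A \cup (e + B(e)) \quad \text{and} \quad B' := B \setminus B(e). \end{displaymath}
Then $0 \in B'$ and $|B'| < |B|$. At levels up to $R$, we have $A' + B' \subset A + B$. Indeed, if $f \in B(e)$ and $f' \in B'$, and $e + f + f'$ has level at most $R$, then $e + f' \in A$. So it only remains to check \eqref{star} for $A'$ and $B'$. We have
\begin{equation}\label{loss} A'[0,r] + B'[1,r] = A[0,r] + B[1,r] - B(e)[r - \lambda + 1,r]. \end{equation}
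If the last term vanishes, there is nothing to prove. If not, let $\beta$ be the least level in $[r - \lambda + 1,r]$ of an element of $B(e)$. Then $\beta \geq 1$ and $r - \beta < \lambda$. By \eqref{split}, \eqref{star} and \eqref{initial}, the right hand side of \eqref{loss} is at least
\begin{align*} A[0,r] + B[1,\beta - 1] & \geq A[0,\beta - 1] + B[1,\beta - 1] + A[0,r - \beta] \\
& \geq \sigma\beta + \sigma(r - \beta + 1) = \sigma(r + 1). \end{align*}
This closes the induction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bo} J. Bourgain, \emph{The discretized sum-product and projection theorems}, J. Anal. Math. \textbf{112} (2010), 193--236.

\bibitem{BG} J. Bourgain and A. Gamburd, \emph{A spectral gap theorem in $SU(d)$}, J. Eur. Math. Soc. \textbf{14} (2012), 1455--1511.

\bibitem{C+} P. Cholak, M. Cs\"ornyei, N. Lutz, P. Lutz, E. Mayordomo and D. M. Stull, \emph{Bounding the dimension of exceptional sets for orthogonal projections}, Proc. Amer. Math. Soc. \textbf{154} (2026), 4257--4266.

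\bibitem{CPZ} A. Cohen, C. Pohoata and D. Zakharov, \emph{Lower bounds for incidences}, arXiv:2409.07658.

\bibitem{CSWZ} A. Cohen, P. Shmerkin, H. Wang and D. Zakharov, \emph{Spread-out Furstenberg sets II: general configurations and fractal restricted projections}, arXiv:2610.13682.

\bibitem{Dy} F. J. Dyson, \emph{A theorem on the densities of sets of integers}, J. London Math. Soc. \textbf{20} (1945), 8--14.

\bibitem{El} G. Elekes, \emph{On the number of sums and products}, Acta Arith. \textbf{81} (1997), 365--367.

\bibitem{Fa} K. Falconer, \emph{Fractal Geometry: Mathematical Foundations and Applications}, 2nd ed., Wiley, 2003.

\bibitem{FO} K. F\"assler and T. Orponen, \emph{On restricted families of projections in $\R^{3}$}, Proc. London Math. Soc. \textbf{109} (2014), 353--381.

\bibitem{Gr} B. Green, \emph{A Szemer\'edi-type regularity lemma in abelian groups, with applications}, Geom. Funct. Anal. \textbf{15} (2005), 340--376.

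\bibitem{He} W. He, \emph{Discretized sum-product estimates in matrix algebras}, J. Anal. Math. \textbf{139} (2019), 637--676.

\bibitem{Ho} M. Hochman, \emph{On self-similar sets with overlaps and inverse theorems for entropy in $\R^{d}$}, arXiv:1503.09043.

\bibitem{Hop} H. Hopf, \emph{Ein topologischer Beitrag zur reellen Algebra}, Comment. Math. Helv. \textbf{13} (1941), 219--239.

\bibitem{KT} N. H. Katz and T. Tao, \emph{Some connections between Falconer's distance set conjecture and sets of Furstenburg type}, New York J. Math. \textbf{7} (2001), 149--187.

\bibitem{Ka} R. Kaufman, \emph{On Hausdorff dimension of projections}, Mathematika \textbf{15} (1968), 153--155.

\bibitem{KM} R. Kaufman and P. Mattila, \emph{Hausdorff dimension and exceptional sets of linear transformations}, Ann. Acad. Sci. Fenn. Ser. A I Math. \textbf{1} (1975), 387--392.

\bibitem{Ma} H. B. Mann, \emph{A proof of the fundamental theorem on the density of sums of sets of positive integers}, Ann. of Math. \textbf{43} (1942), 523--527.

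\bibitem{Ob} D. M. Oberlin, \emph{Restricted Radon transforms and projections of planar sets}, Canad. Math. Bull. \textbf{55} (2012), 815--820.

\bibitem{Or1} T. Orponen, \emph{A discretised projection theorem in the plane}, arXiv preprint, 2014.

\bibitem{Or2} T. Orponen, \emph{On the projections of Ahlfors regular sets in the plane}, arXiv preprint, 2024.

\bibitem{OS1} T. Orponen and P. Shmerkin, \emph{Projections, Furstenberg sets, and the $ABC$ sum-product problem}, arXiv:2301.10199.

\bibitem{OS2} T. Orponen and P. Shmerkin, \emph{Spread-out Furstenberg sets I: the sticky case}, arXiv:2610.13677.

\bibitem{PS} Y. Peres and W. Schlag, \emph{Smoothness of projections, Bernoulli convolutions, and the dimension of exceptions}, Duke Math. J. \textbf{102} (2000), 193--251.

\bibitem{RW} K. Ren and H. Wang, \emph{Furstenberg sets estimate in the plane}, arXiv:2308.08819.

\bibitem{Sh} J. Shen, \emph{$p$-adic sum-product, projections, and Furstenberg sets}, arXiv:2607.12251.

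\bibitem{So} J. Solymosi, \emph{Bounding multiplicative energy by the sumset}, Adv. Math. \textbf{222} (2009), 402--408.

\bibitem{St} E. Stiefel, \emph{\"Uber Richtungsfelder in den projektiven R\"aumen und einen Satz aus der reellen Algebra}, Comment. Math. Helv. \textbf{13} (1941), 201--218.

\bibitem{To} C. D. T\'oth, \emph{The Szemer\'edi--Trotter theorem in the complex plane}, Combinatorica \textbf{35} (2015), 95--126.

\bibitem{Wu} M. Wu, \emph{Projection theorems with countably many exceptions and applications to the exact overlaps conjecture}, arXiv preprint, 2025.

\bibitem{Yu} S. Yuzvinsky, \emph{Orthogonal pairings of Euclidean spaces}, Michigan Math. J. \textbf{28} (1981), 131--145.

\bibitem{Za} J. Zahl, \emph{A Szemer\'edi--Trotter type theorem in $\R^{4}$}, Discrete Comput. Geom. \textbf{54} (2015), 513--572.

\end{thebibliography}

\end{document}
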